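# Stable blow-up for the Navier–Stokes–Fourier system: singularities need not be statistically negligible

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the unforced three-dimensional Navier–Stokes–Fourier system with constant transport coefficients, for a perfect gas corrected by an arbitrarily small covolume. If the specific heat and the bulk viscosity are large, the periodic initial data whose solutions blow up contain a non-empty open set. No symmetry is imposed and there is no vacuum. Hence blow-up has positive probability for all random data of full support, and convergent numerical methods cannot be bounded in probability.

**Keywords:** Navier–Stokes–Fourier system, stable blow-up, random data, covolume, converging viscous shock.

**MSC:** 35Q30, 35B44, 35C06, 76N10, 65C05

## 1 Introduction

A viscous, heat conducting gas in the periodic box $\mathbb T^3$ is described by its density $\varrho$, temperature $\vartheta$ and velocity $u$.

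### 1.1 Field equations

The balances of mass, momentum and internal energy are

$$
\begin{aligned}
&\partial_t\varrho+\operatorname{div}(\varrho u)=0,\qquad \partial_t(\varrho u)+\operatorname{div}(\varrho u\otimes u)+\nabla p=\operatorname{div}\mathbb S,\\
&\partial_t(\varrho e)+\operatorname{div}(\varrho eu)-\kappa\Delta\vartheta=\mathbb S:\mathbb Du-p\operatorname{div}u .
\end{aligned}\tag{1.1}
$$

Here $\mathbb Du$ is the symmetric gradient, $\mathbb S=2\mu(\mathbb Du-\frac13\operatorname{div}u\,\mathbb I)+\eta\operatorname{div}u\,\mathbb I$, and $\mu,\eta,\kappa$ are positive constants.

### 1.2 Equation of state

We use the Noble–Abel law

$$
p=\frac{\varrho\vartheta}{1-b\varrho},\qquad e=c_v\vartheta,\qquad b>0. \tag{1.2}
$$

It is thermodynamically stable and satisfies Gibbs' relation with entropy $c_v\log\vartheta+\log(1/\varrho-b)$. The covolume $b$ accounts for the size of the molecules; $b=0$ gives the Boyle–Mariotte law.

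### 1.3 Problems with uncertain data

Feireisl, Lukáčová-Medviďová, She and Yuan [11] proved convergence of stochastic collocation and Monte Carlo methods under the assumption that the numerical solutions are *bounded in probability*; see also [10, 12, 17]. The assumption expresses the hypothesis that singular solutions are statistically negligible. The known singularities are compatible with this hypothesis.

1. Merle, Raphaël, Rodnianski and Szeftel [18] constructed isentropic viscous implosions. Further adiabatic exponents are covered in [4, 21], and non-radial data in [5].
2. Gu and Huang [13] recently constructed radial implosions for (1.1) with $b=0$.
3. These solutions follow an Euler profile, and the data are tuned to remove finitely many unstable directions. Computations [2] indicate that the profiles are unstable even in the radial class.
4. The inviscid implosions of Chen, Shkoller and Vicol [6] are stable subject to finitely many compatibility conditions, including zero pressure at the centre.

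We show that the hypothesis fails for (1.1), (1.2). To our knowledge, this is the first open set of smooth data, without symmetry or vacuum, that leads to blow-up in an unforced compressible Navier–Stokes system with constant coefficients.

### 1.4 Strategy of the proof

A viscous shock runs into a pocket of compressible gas and leaves almost close-packed fluid behind. This nearly incompressible fluid focuses its inflow on the shrinking pocket.

1. Near close packing, convection is of lower order. We construct a self-similar solution of the leading system.
2. We linearise. For large $c_v$ the problem reduces to Kummer's equation in the pocket and to a hypergeometric equation far outside it.
3. We match the two regions, for all frequencies and spherical harmonics, and find that the only non-decaying modes come from symmetries.
4. We return to (1.1) by a renormalisation argument.

Converging shocks go back to Guderley [14], and were studied in a covolume gas by Roberts and Wu [20]. Congested flows and their planar fronts appear in [16, 8]. Our formal limit is an elliptic–parabolic equation as in [1], and the collapse resembles the extinction of a Hele-Shaw bubble [9]. We use Ważewski's method [23], the red-shift idea [7], renormalisation as in [3], and the damping of high derivatives by scaling as in [18].

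The main theorem is stated in Section 2. Sections 3 and 4 treat the profile and its modes, Section 5 completes the proof, and Section 6 deals with random data.

## 2 Strong solutions

### 2.1 Local existence

Let $X_N$ be the set of $(\varrho,\vartheta,u)\in H^N(\mathbb T^3)$ with $0<\varrho<1/b$ and $\vartheta>0$. We use the following classical result [22].

**Theorem 2.1 (Local existence).** *Let $N\ge4$. Data in $X_N$ generate a unique strong solution in $C([0,T_{\max});X_N)$. If $T_{\max}<\infty$, then either its $H^N$ norm is unbounded or the values of $(\varrho,\vartheta)$ leave every compact subset of $(0,1/b)\times(0,\infty)$.*

### 2.2 Blow-up

**Theorem 2.2 (Stable blow-up).** *For every sufficiently large $c_v$ there are $N$ and $\delta_*>0$ with the following property. Let $b>0$, $\mu+\kappa\le\delta_*\eta$ and $T>0$. Then there is a non-empty open set $\mathcal U\subset X_N$ on which $T_{\max}<T$. For data in $\mathcal U$ and $t\to T_{\max}$ we have $\max\varrho(t)\to1/b$ and*

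$$
(T_{\max}-t)^{-1/3}\lesssim\|u(t)\|_{\infty},\ \|\vartheta(t)\|_\infty^{1/2}\lesssim(T_{\max}-t)^{-1/2}.
$$

**Remark 2.3.** The covolume may be arbitrarily small, but the proof needs $b>0$. The Boyle–Mariotte law and the Dirichlet conditions of [11] are not covered.

### 2.3 The leading system

Rescaling density and time, we may assume $b=1$ and $\frac43\mu+\eta=1$. Put

$$
g=1/\varrho-1,\qquad d=\operatorname{div}u,\qquad \varepsilon=1/c_v,\qquad\gamma=1+\varepsilon .
$$

Dropping convection, replacing $1+g$ by $1$, and setting $\mu=\kappa=0$ gives

$$
g_t=d,\qquad u_t+\nabla q=0,\qquad\vartheta_t=-\varepsilon qd,\qquad p=\vartheta/g,\qquad q=p-d. \tag{2.1}
$$

This system is invariant under translations, parabolic scaling, and $(g,u,\vartheta)\mapsto(Ag,Au,A^2\vartheta)$.

## 3 The self-similar profile

In Sections 3 and 4, $\varepsilon\to0$ and all constants are independent of $\varepsilon$. We write $\tilde O(f)$ for a quantity bounded by $C|\log\varepsilon|^Cf$.

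Let $\tau=-t$, $y=|x|/\sqrt\tau$ and $\mathcal D=\frac y2\partial_y$. We seek

$$
g=\tau^\alpha G(y),\qquad u=\tau^{\alpha-1/2}U(y)\,x/|x|,\qquad\vartheta=\tau^{2\alpha-1}\Theta(y).
$$

With $\bar d=U'+2U/y$, $\bar p=\Theta/G$ and $\bar q=\bar p-\bar d$, the equations are

$$
(\mathcal D-\alpha)G=\bar d,\qquad(\mathcal D+\tfrac12-\alpha)U=-\bar q',\qquad(\mathcal D+1-2\alpha)\Theta=-\varepsilon\bar q\bar d. \tag{3.1}
$$

Set $\omega=\bar q+(\frac12+\alpha)yU$, $\mathcal K=\mathcal D+1-\alpha$ and $a=(\bar p+\varepsilon\bar q)/G$. Then

$$
(y\bar q)'=\omega-\tfrac12y^2\bar d,\qquad\omega'=\alpha y\bar d, \tag{3.2}
$$

$$
\mathcal K\bar p=-a\bar d,\qquad\mathcal K\bar q=(\tfrac12-\alpha)\bar q+\tfrac12\omega-\tfrac14y^2\bar d. \tag{3.3}
$$

Let $\alpha\sqrt{8/\varepsilon}\in[0.9,1.1]$ and $\zeta=y^2/4$, and let $M$ be Kummer's function. The pressureless solution is

$$
G_0=M(-\alpha,\tfrac32,\zeta),\qquad q_0=(\alpha-\mathcal D)G_0=\alpha M(1-\alpha,\tfrac32,\zeta).
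$$

Let $R$ be the zero of $G_0$, and put $X=R^2/4$, $E=e^{\zeta-X}$. The power series give $\alpha\Gamma(\frac32)e^XX^{-3/2}\to1$, so $X\sim\log(1/\alpha)$. They also give $E\lesssim q_0\lesssim R^3E$ on $[0,R]$, and

$$
1-G_0\sim E,\qquad q_0\sim XE,\qquad\mathcal Dq_0\sim X^2E\qquad\text{for }|X-\zeta|\le\sqrt X. \tag{3.4}
$$

Finally, set $\varepsilon_1=\varepsilon^{9/10}$, $Y=R+4\varepsilon_1$, $I=[R-\varepsilon_1,Y]$, and

$$
c^2=\bar p/G,\qquad k=-\bar d/G,\qquad m=y/c,\qquad L=\sqrt{2X/\varepsilon},\qquad z=y/L .
$$

**Proposition 3.1 (Profile).** *For small $\varepsilon$ there is $\alpha\sim\sqrt{\varepsilon/8}$ such that (3.1) has a smooth solution on $[0,\infty)$ with $G(0)=1$, $G,\Theta>0$, and the following properties.*

*(i) On $[0,R-\varepsilon_1]$,*

$$
G=G_0+\tilde O(\varepsilon)\gtrsim\min\{1,R-y\},\qquad\bar q=q_0+\tilde O(\varepsilon E),\qquad\bar p=\tilde O(\varepsilon E/G),
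$$

*and $0<a=\tilde O(\varepsilon E/G^2)$, $\mathcal K\bar q=\mathcal Kq_0+\tilde O(\varepsilon^{1/10}E)$.*

*(ii) On $I$ we have $\bar q=q_0(R)+\tilde O(\varepsilon_1)$, $\Theta\sim\varepsilon X/2$, $G\gtrsim\varepsilon$, $\mathcal K\bar q=\tilde O(1)$, $0<a=\tilde O(1/\varepsilon)$ and $\int_Ia|\bar d|=\tilde O(1)$. On $[R+\varepsilon_1,Y]$ we have $a\gtrsim1/\varepsilon$.*

*(iii) For $y\ge R+2\varepsilon_1$ and each $j\ge0$,*

$$
0<k\le\tfrac12+o(1),\qquad|\mathcal D^jk|\lesssim\frac1{m+2},\qquad c\asymp\frac L{1+z},\qquad y^2\Theta\asymp\alpha^2X^2(1+z)^{4\alpha}.
$$

*Moreover, $c/L\to c_\infty$ in $C^j_{\rm loc}(0<z<\infty)$, where $1/c_\infty-c_\infty=z$.*

*(iv) For fixed $\varepsilon$, the functions $1/G$, $U$, $\Theta$ and all their derivatives tend to zero as $y\to\infty$.*

**Proof.** **Step 1 – the core.** In the variable $\zeta$, (3.1) is a Fuchsian system for $G,\Theta,\bar q,U/y$ without positive integer exponents. It has a unique analytic solution with $G(0)=1$, and $\Theta(0)=\varepsilon\alpha^2/(1-2\alpha-\varepsilon\alpha)$. Divide $G-1,\bar q,U$ by $\alpha$ and $\Theta$ by $\varepsilon\alpha^2$. Analytic dependence on $(\alpha,\varepsilon)$ shows that $\Theta$, $G-G_0$ and $\bar q-q_0$ are $O(\varepsilon\alpha^2)$ on $[0,1]$, together with their derivatives.

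Continue as long as $|\bar d|+|\bar q|\le R^4E$, $G\ge G_0/2$ and $y\le R-\varepsilon_1$. Then $\Theta=\tilde O(\varepsilon E^2)$ by (3.1). By (3.2), the deviations $\tilde Q,\tilde\omega$ of $y\bar q,\omega$ from their pressureless values satisfy

$$
\tilde Q'=\tfrac y2\tilde Q+\tilde\omega-\tfrac12y^2\bar p,\qquad\tilde\omega'=-\alpha\tilde Q+\alpha y\bar p .
$$

With $S=\sup|\tilde Q|/E$ we get $|\tilde\omega|\le\tilde O(\alpha E)(S+\varepsilon)$ and $S\le\tilde O(\alpha S+\varepsilon)$. Hence $S=\tilde O(\varepsilon)$, and then $G-G_0=\tilde O(\varepsilon)$. This closes the bootstrap and proves (i). By (3.4), at $y=R-\varepsilon_1$ we have $\Theta\sim\varepsilon X/2$, $\omega\sim-2\alpha X$ and $G\sim R\varepsilon_1/2$.

**Step 2 – the shock layer.** While $\bar d<0$ on $I$, we have $|\bar d|\le\bar q$. Thus $\bar q$, $\omega/\alpha$ and $\Theta/\varepsilon$ vary by $\tilde O(\varepsilon_1)$. At a zero of $\bar d$, (3.3) would give $\mathcal D\bar d=-\mathcal K\bar q<0$. So $\bar d$ stays negative, and $G\ge\Theta/\bar q\gtrsim\varepsilon$. Integrating $\mathcal K\bar p=-a\bar d$ bounds $\int_Ia|\bar d|$.

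As long as $G\ge10\,\Theta/\bar q$, we have $G'\le-(0.9+o(1))R/2$. Hence $G\lesssim\varepsilon$ for $y\ge R+\varepsilon_1/2$. The equation $(\mathcal K+a)\bar d=-\mathcal K\bar q$ now gives $\bar d=\tilde O(\varepsilon)$ and $c\sim L$ for $y\ge R+3\varepsilon_1/4$. This proves (ii).

**Step 3 – shooting.** Let $\beta=-\omega/(y\sqrt\Theta)$ and $\varepsilon'=\frac\varepsilon2k(1+k/c^2)$. Equations (3.1)–(3.3) become

$$
\mathcal Dk=c^2F+(1-\varepsilon)k^2-(\tfrac12+\alpha)k,\qquad F=(\tfrac14m^2-\gamma)k+\tfrac12-\alpha-\tfrac12\beta m, \tag{3.5}
$$

$$
\mathcal D\log c=k-\tfrac12+\varepsilon',\qquad\mathcal D\beta=\alpha(\tfrac12mk-\beta)-\varepsilon'\beta,\qquad\mathcal D\log(y\sqrt\Theta)=\alpha+\varepsilon'. \tag{3.6}
$$

At $R+\varepsilon_1$, the fast equation (3.5) has relaxed $k$ to $\frac12+O(\alpha+m)$, and $\beta\sim\frac12\alpha\sqrt{8/\varepsilon}$. We follow the solution while $\mathsf k=(m+2)k\in[\frac12,\frac32]$. In this tube $\mathcal D\log m\ge\frac15$.

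For $m\le1$, the curves $k=\frac12\pm C(\alpha+m)$ are barriers. Therefore $c=L\exp(O(m)+o(1))$, and $\beta$ changes by $\tilde O(\alpha)$. For $m\ge1$ we have $\mathcal D\log(yc)=O(1/m)$, so $yc\asymp L^2$. Also, (3.5) gives $\frac12mk-\beta=2\mathcal Dk/(yc)+O(1/m)$. Integrating by parts in (3.6), we see that $\beta$ changes by $O(\alpha)$ for as long as the solution stays in the tube.

Now $\mathcal D\mathsf k=c^2m(m+2)H$, where

$$
H=(\mathsf k-1)\Big(\frac14-\frac1{2m}\Big)-\frac12\Big(\beta-\frac12\Big)+o(1)+O(\alpha/m).
$$

The remainder is a smooth function of $m,\mathsf k,c^{-2}$, and it is $o(1)$ in $C^1$ for $m$ in compact subsets of $(0,\infty)$. On the boundary of the tube, $H$ can vanish only for $m$ in such a set. At such a zero,

$$
\mathcal DH=\frac{(\mathsf k-1)(1-k)}{2m}+o(1)
$$

has the sign of $\mathsf k-1$. So every tangency is exterior, and every exit is transversal.

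Suppose $\beta-\frac12$ exceeds a positive constant. Then the solution cannot leave through $\mathsf k=\frac32$ while $m\le2$. Near $m=2$, $H$ is negative and bounded away from zero, so the solution leaves through $\mathsf k=\frac12$. In the same way it leaves through $\mathsf k=\frac32$ if $\frac12-\beta$ exceeds a positive constant.

The two exit sets of parameters $\alpha$ are thus open, disjoint and non-empty. Hence some solution never leaves the tube, and for it $\beta=\frac12+o(1)$.

**Step 4 – derivatives.** We bound $k_j=\mathcal D^jk$ by induction on $j\ge1$. Differentiating (3.5) gives

$$
\mathcal Dk_j=\big(c^2(\tfrac14m^2-\gamma)+O(1)\big)k_j+O\big(c^2(1+m)\big).
$$

Fix a small $m_0>0$. For $m\le2-m_0$ we integrate forwards. The initial value is polynomial in $1/\varepsilon$ and is damped within a distance $\varepsilon_1/2^j$. For $m\ge2+m_0$ we integrate backwards from infinity, where $k_j$ is polynomially bounded by (3.5). In both regions $k_j=O(1/(m+2))$.

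For $|m-2|\le m_0$, one more differentiation gives

$$
\mathcal D^2k_j=(\cdots)\mathcal Dk_j+c^2\big(B_jk_j+O(1)\big),\qquad B_j=2(j+1)(1-k)-2(k-\tfrac14)+O(m_0)+o(1).
$$

Since $B_j\ge1$, the maximum principle bounds $k_j$ there.

It follows that $F\to0$, hence $k-1/(m+2)\to0$, on bounded ranges of $m$. Integrating (3.6) gives (iii). At infinity $k=O(y^{-2})$, so $G\asymp y^{2\alpha}$, $\Theta\asymp y^{4\alpha-2}$ and $U=O(y^{2\alpha-1})$, with the corresponding derivative bounds. ∎

## 4 Linear stability

### 4.1 Modes

In this section $g,u,\vartheta,\pi,d,q$ denote the perturbations of $g,u,\vartheta,p,d,q$ in the linearisation of (2.1) about the profile. A *mode* is a solution that scales like $\tau^{-\lambda}$ times the profile, is $C^4$, and is polynomially bounded together with its derivatives up to that order. *Generalised modes* may also contain powers of $\log\tau$.

The symmetries give five modes. They correspond to amplitude ($\lambda=0$), space translations ($\lambda=\frac12$) and time translation ($\lambda=1$).

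**Proposition 4.1 (Mode stability).** *For small $\varepsilon$, every generalised mode with $\operatorname{Re}\lambda\ge0$ is a combination of the five symmetry modes.*

Put $\delta=\lambda-\alpha$ and $D=\mathcal D+\delta$. Since $(D+1)\operatorname{curl}u=0$, the vorticity vanishes. We fix a spherical harmonic of degree $\ell$ and write $u=\nabla\varphi$ with $\varphi_t=-q$. We set

$$
V=\frac{\ell(\ell+1)}{y^2},\qquad\Delta_\ell=\partial_y^2+\frac2y\partial_y-V,\qquad|u|^2=|\varphi'|^2+V|\varphi|^2 .
$$

Define $w=\varphi-g$, and define $\chi$ by $\vartheta=\varepsilon(-\bar qg+\bar d\varphi+\chi)$. The linearised equations are

$$
\Delta_\ell\varphi=Dg,\qquad Dw=f:=-\pi=ag-\frac\varepsilon G(\bar d\varphi+\chi),\qquad(D+1-\alpha)\chi=g\,\mathcal K\bar q-\varphi\,\mathcal K\bar d. \tag{4.1}
$$

The exponents at $y=0$ are $\ell$, $-\ell-1$, $-2\delta+o(1)$ and $-2\delta-2+o(1)$. Hence the regular solutions form a line, spanned by a solution $v_\lambda$ that is analytic in $\lambda$. We normalise it by $\varphi\sim y^\ell$.

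For $\ell=0$ and $\lambda$ near $\alpha$, the additive constant in $\varphi$ is singular. There we normalise by $g(0)=1$, which makes $g,u,\vartheta,q$ analytic.

The entropy perturbation is $\sigma=\vartheta/\Theta+\varepsilon g/G$.

### 4.2 Interior estimates

The regular solution of $\Delta_\ell\Phi=D\Phi$ is

$$
\Phi=y^\ell M(\delta+\tfrac\ell2,\ell+\tfrac32,\zeta).
$$

Fix a large constant $\Lambda_1$. Let $h=|\Phi|$, except that $h=1+|\delta|e^\zeta$ when $\ell=0$ and $|\lambda|\le\Lambda_1$. Put $n=1+\ell+|\lambda|^{1/2}$ and $n_1=1+\ell+|\lambda|$. The constants below do not depend on $\lambda$ or $\ell$.

**Lemma 4.2 (Interior).** *Let $\operatorname{Re}\lambda\ge0$, or let $\ell=0$ and $|\lambda|\le\frac1{10}$. If $\ell=0$, assume also $|\delta|\ge\alpha$. Then $\varphi=\Phi+\tilde O(\varepsilon^{4/5})h$ and $g,\chi=\tilde O(h)$ on $[0,Y]$, and $w=\tilde O(\varepsilon/G)h$ on $[0,R-\varepsilon_1]$. At $y=Y$,*

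$$
\varphi'=\Phi'+\tilde O(\varepsilon^{-1/10}+\varepsilon^{4/5}n)h,\qquad\varphi'=\Phi'-\tfrac R2\Phi+\tilde O(\varepsilon^{4/5}n^3)h, \tag{4.2}
$$

$$
\partial_y^ig=\tilde O\big(n_1^i\min\{1,n_1/a\}\big)h,\qquad\partial_y^i\pi=\tilde O(an_1^i)h\quad(i\le4),\qquad\sigma=\tilde O(h). \tag{4.3}
$$

**Proof.** **Step 1 – the Green function.** If $\operatorname{Re}\mathsf a\ge0$, then $|M(\mathsf a,\mathsf b,\cdot)|$ is non-decreasing, because

$$
\big(\zeta^{\mathsf b}e^{-\zeta}\operatorname{Re}(\bar MM')\big)'=\zeta^{\mathsf b-1}e^{-\zeta}\big(\zeta|M'|^2+\operatorname{Re}\mathsf a\,|M|^2\big)\ge0 .
$$

So $h/y^\ell$ is non-decreasing for $\ell\ge1$.

The function $ye^{-y^2/8}\Phi$ solves $\psi''=(V+\delta+y^2/16-\frac34)\psi$. For $\ell=0$ and $|\lambda|\ge\Lambda_1$, the Liouville–Green approximation [19, Ch. 6] shows that $h\asymp1$ up to $y=|\lambda|^{-1/2}$. Beyond this point $h$ grows, up to a constant factor, at an exponential rate $\gtrsim|\lambda|^{1/2}$. For any $\ell$, the same approximation gives

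$$
\Phi'/\Phi=\sqrt{V+\lambda}+\tilde O(1)\quad\text{at }y=Y,\text{ if }n\ge R^C. \tag{4.4}
$$

Here the monotonicity of $h$ excludes the recessive solution.

By (4.1), $\varphi=\Phi-\int_0^y\mathcal G(y,y')f(y')\,dy'$, where

$$
\mathcal G(y,y')=\Phi(y)\Phi(y')\,y'^2e^{-\zeta'}\int_{y'}^y\frac{e^{s^2/4}}{s^2\Phi(s)^2}\,ds .
$$

Let $P=e^{\zeta-\zeta'}h(y)/h(y')$. Monotonicity gives $|\mathcal G|\le\tilde O(y-y')P$. For $y\in I$ it gives

$$
|\partial_y\mathcal G|\le\tilde O\big(1+n(y-y')\big)P,\qquad|\partial_{y'}\partial_y\mathcal G|\le\tilde O(n^2)P\quad(y'\ge R-1).
$$

For $\ell=0$ and $|\lambda|\le\Lambda_1$, the same bounds follow from the large-$\zeta$ expansions of the two Kummer solutions.

**Step 2 – bootstrap.** Assume $\varphi,g=\tilde O(h)$. Integrating the equation for $\chi$ and using Proposition 3.1 gives $\chi=\tilde O(E)h$. Therefore

$$
f=\tilde O(\varepsilon E/G^2)h\ \text{ on }[0,R-\varepsilon_1],\qquad f=\tilde O(1/\varepsilon)h\ \text{ on }I .
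$$

The kernel bound gives $\varphi-\Phi=\tilde O(\varepsilon+\varepsilon_1^2/\varepsilon)h$.

In the core, $w=\int_0^y(y'/y)^{2\delta}f\,\frac{2\,dy'}{y'}=\tilde O(\varepsilon/G)h$. For $\ell=0$ we start this integration at $y_0=(1+|\lambda|)^{-1/2}$. On $[0,y_0]$ we have $w(0)=f(0)/\delta=O(\varepsilon)$, and $D^{-1}$ is bounded on functions that are $O(y/y_0)$. A contraction argument therefore gives $w=O(\varepsilon)$ there.

On $I$ we use

$$
(D+a)w=a\varphi-\frac\varepsilon G(\bar d\varphi+\chi).
$$

Since $a>0$, this yields $|w|\le2\sup_I|\varphi|+o(h)$. The bootstrap closes.

**Step 3 – derivatives.** The first formula in (4.2) follows from the bound on $\partial_y\mathcal G$, and it holds throughout $I$. On $[R+\varepsilon_1,Y]$ we use

$$
(D+a)g=D\varphi+\frac\varepsilon G(\bar d\varphi+\chi). \tag{4.5}
$$

It gives $g=\tilde O(\varepsilon_1n_1)h$ for $y\ge R+2\varepsilon_1$.

For such $y$, write $f=Dw$ on $[R-1,y]$ and integrate by parts in $\int\partial_y\mathcal G\,f$. Since $\partial_y\mathcal G(y,y)=1$, the boundary term in $\varphi'$ is $-\frac y2w=-\frac y2(\varphi-g)$. Since $\int|w|=\tilde O(\varepsilon_1)h$ and $e^{\zeta-\zeta'}\le\varepsilon^{-o(1)}$, the remaining terms are $\tilde O(\varepsilon^{4/5}n^3)h$. This proves the second formula. Together, the two formulas give $\varphi'=\tilde O(n)h$ on $[R+2\varepsilon_1,Y]$.

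If $a\le R^Cn_1$, we obtain (4.3) by differentiating (4.1), each derivative costing $\tilde O(n_1)$. Otherwise, differentiate (4.5) $i$ times and eliminate $\partial_y^{i+1}\varphi$ by $\Delta_\ell\varphi=Dg$. This gives a first-order equation for $\partial_y^ig$ with coefficient $a(1+o(1))$ and, by induction, source $\tilde O(n_1^{i+1})h$. Its initial value is polynomial in $1/\varepsilon$ and is damped out before $Y$. The bounds for $\pi$ and $\sigma$ follow from their definitions. ∎

### 4.3 Exterior estimates

To treat multiplicities, we allow solutions of the form

$$
\tau^{-\lambda}v+s\,\frac{\tau^{-\lambda}-\tau^{-\lambda_*}}{\lambda-\lambda_*}\,v_* , \tag{4.6}
$$

with the scaling of the profile understood. Here $v_*$ is a symmetry mode, namely the corresponding derivative of the profile, $\lambda_*$ is its eigenvalue, and $v$ is polynomially bounded. We allow $s\ne0$ only for bounded $\lambda$.

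A subscript $j$ now denotes $\partial_t^j$ at $\tau=1$. Thus $\varphi_{j+1}=-q_j$. For each field $f$,

$$
f_{j+1}=(\mathcal D+\lambda+\text{const})f_j+sf_{*,j}. \tag{4.7}
$$

Put

$$
e_j=|u_j|^2+\frac{|\pi_j|^2}{\gamma c^2},\qquad e=e_0+e_1+e_2,\qquad\Omega=\exp\big(-K(z-z_1)_+\big),
$$

$$
\mathcal E=\int_Y^\infty\Omega\Big(e+\sum_{j\le2}|d_j|^2\Big)y^2dy ,
$$

$$
\begin{aligned}
\mathcal F=&-\tfrac12y^3\big(e_2+M_1e_1+e_0+\tfrac52\operatorname{Re}u_2\cdot\bar u_1\big)\\
&-y^2\operatorname{Re}\big(2q_2\bar\varphi_2'+2M_1q_1\bar\varphi_1'+2q_0\bar\varphi_0'+\tfrac52q_2\bar\varphi_1'\big).
\end{aligned}
$$

Here $M_1,z_1,K$ are large constants, chosen in this order. A bar over a perturbation denotes complex conjugation.

**Lemma 4.3 (Exterior).** *Let $\operatorname{Re}\lambda\ge0$ and $\Sigma=\alpha^2X^2L|\sigma(Y)|^2$. There are constants $c_0,\Lambda_0>0$ such that the following hold.*

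*(a) If $s=0$ and $|\lambda|+\ell\ge\Lambda_0$, then $\mathcal F(Y)+c_0\mathcal E\lesssim\Sigma$.*

*(b) In all cases,*

$$
\mathcal E\lesssim\mathcal B:=R^C\Big(|s|^2+\sum_{j\le2}\big(|u_j|^2+|q_j|^2+|\pi_j|^2\big)(Y)\Big)+\Sigma .
$$

*Moreover,*

$$
\int_Y^\infty\Omega\,\Theta|\sigma|^2y^2dy\lesssim\Sigma+\tilde O(\varepsilon^{3/2})\mathcal E+\tilde O(|s|^2). \tag{4.8}
$$

**Proof.** **Step 1 – the entropy.** We have $g=(\bar p\sigma-\pi)/(\gamma c^2)$ and

$$
\sigma_t=-\frac{2\varepsilon k\,d}{\bar p}-\frac{\varepsilon k^2}{\gamma c^2}\Big(\sigma+\frac{\varepsilon\pi}{\bar p}\Big).
$$

Recall that $\bar p=c\sqrt\Theta$ and $k/c^2\lesssim L^{-2}$. Integration from $Y$ gives

$$
|\sigma(y)|\lesssim|\sigma(Y)|+\frac\varepsilon{\alpha X}\int_Y^y\big(k\sqrt{e_0}+\tfrac kc|d_0|\big)dy'+|s|\log y .
$$

The Cauchy–Schwarz inequality and Fubini's theorem yield (4.8).

**Step 2 – the energy inequality.** Let $\tilde k=(c^2)_t/c^2=2k+O(\varepsilon)$, so that $\tilde k\le1+o(1)$. Differentiating $g_t=d$ gives

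$$
-\gamma c^2d_j=\pi_{j+1}-(j+1)\tilde k\pi_j+k\,O\Big(\bar p|\sigma|+\sum_{i<j}|\pi_i|+\varepsilon\sum_{i\le j}(|\pi_i|+|d_i|)\Big). \tag{4.9}
$$

Combining this with $u_t=-\nabla q$ and $q=\pi-d$, we obtain

$$
\partial_te_j+2\operatorname{div}\operatorname{Re}(q_j\bar u_j)=-2|d_j|^2+(2j+1)\tilde k\frac{|\pi_j|^2}{\gamma c^2}+\dots,
$$

$$
\partial_t\operatorname{Re}(u_2\cdot\bar u_1)+\operatorname{div}\operatorname{Re}(q_2\bar u_1)=|u_2|^2-\frac{|\pi_2|^2}{\gamma c^2}-\operatorname{Re}(d_2\bar d_1)+\dots
$$

The dots stand for the contributions of the lower-order terms in (4.9).

We replace $\partial_t$ using (4.7) and use $y^2\mathcal Df=(y^3f/2)'-\frac32y^2f$. In $\mathcal F'/y^2$, the coefficient of $|u_2|^2$ is then $\frac72-\frac52+2\operatorname{Re}\lambda-o(1)$. The coefficient of $|\pi_2|^2/(\gamma c^2)$ is $\frac72+\frac52-5\tilde k+2\operatorname{Re}\lambda-o(1)$. Both are at least $1+2\operatorname{Re}\lambda-o(1)$. Young's inequality gives

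$$
y^{-2}\mathcal F'\ge c_0\Big(e_2+e\operatorname{Re}\lambda+\sum_{j\le2}|d_j|^2\Big)-C\big(e_0+e_1+\Theta|\sigma|^2+|s|^2e[v_*]\big).
$$

For $z\ge z_1$ we have $c\ll y$, so $-\mathcal F\ge c_0y^3e-Cy^2\sqrt e\sum|d_j|$. In this region $\Omega'\mathcal F$ absorbs $e_0+e_1$ if $K$ is large. By Proposition 3.1, $\int\Omega\,e[v_*]y^2=\tilde O(1)$. Integrating $(\Omega\mathcal F)'$ and using (4.8), we get

$$
\mathcal F(Y)+c_0\mathcal E+c_0\operatorname{Re}\lambda\int_Y^\infty\Omega ey^2\le C\int_Y^{z_1L}(e_0+e_1)y^2+C\Sigma+\tilde O(|s|^2). \tag{4.10}
$$

**Step 3 – large parameters.** If $\operatorname{Re}\lambda$ is large, (4.10) gives (a). Suppose that $\operatorname{Re}\lambda$ is bounded, and let $\tilde\ell=\sqrt{\ell(\ell+1)}$. By (4.7),

$$
\begin{pmatrix}\delta+j-\frac12&\tilde\ell/2\\ \tilde\ell/2&\delta+j\end{pmatrix}\begin{pmatrix}\varphi_j'\\ \sqrt V\varphi_j\end{pmatrix}=\begin{pmatrix}\varphi_{j+1}'-\frac y2d_j\\ \sqrt V\varphi_{j+1}\end{pmatrix}.
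$$

For large $|\lambda|+\ell$, the inverse matrix is $O((|\lambda|+\ell)^{-1})$. Likewise $(|\lambda|+\ell)|q_j|\lesssim|q_{j+1}|+y|u_{j+1}|$. We estimate $y\,d_j$ by (4.9). For $z\le z_1$ this gives

$$
e_0+e_1\lesssim\big((|\lambda|+\ell)^{-2}+L^{-2}\big)\Big(e+\sum|d_j|^2+\Theta|\sigma|^2\Big).
$$

So the integral on the right of (4.10) can be absorbed. This proves (a), and (b) in this range.

**Step 4 – bounded parameters.** Suppose (b) fails along a sequence $\varepsilon\to0$ with $\ell$ fixed and $\lambda$ convergent. Normalise $\mathcal E=1$, so that $\mathcal B\to0$. By (4.10), $\int_Y^{z_1L}(e_0+e_1)y^2$ is bounded below.

This integral does not concentrate in $y\le z_0L$ as $z_0\to0$. For the pressure part this follows from Hardy's inequality and $q_j'=-\varphi_{j+1}'$. For the velocity we use

$$
\big(y^{\ell+1}(\ell\varphi_j-y\varphi_j')\big)'=-y^{\ell+2}d_j,\qquad\big(y^{-\ell}((\ell+1)\varphi_j+y\varphi_j')\big)'=y^{1-\ell}d_j . \tag{4.11}
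$$

By (4.9), $\int_Y^L|d_j|^2y^2\lesssim L^{-2}$ for $j\le1$. Integrate the first identity from $Y$ and, if $\ell\ge1$, the second from $y\asymp L$. This gives $\int_Y^{z_0L}|u_j|^2y^2\lesssim z_0^2+o(1)$.

By (4.7), the fields $L^{3/2}u(Lz)$ and $L^{1/2}\pi(Lz)$ are bounded in $H^2_{\rm loc}(0,\infty)$. They therefore converge along a subsequence to a non-zero mode with finite energy near the origin. By (4.8) and (4.9), its potential $\varphi=\psi/r$ satisfies

$$
(c_\infty^{-2}\psi_t)_t=\psi_{rr}-\ell(\ell+1)r^{-2}\psi,\qquad c_\infty=\mathfrak a^{-1/2},\qquad r=(\mathfrak a-\tau)/\sqrt{\mathfrak a}.
$$

Since $(\partial_t+c_\infty\partial_r)c_\infty=0$, this equation factorises:

$$
(\partial_t-c_\infty\partial_r)\big(c_\infty^{-1}\psi_t+\psi_r\big)=-c_\infty\ell(\ell+1)r^{-2}\psi . \tag{4.12}
$$

Put $\xi=\tau/\mathfrak a\in(0,1)$ and $\psi=\mathfrak a^{1/2-\lambda}f(\xi)$. For $\ell=\lambda=0$ the potential might also contain a multiple of $\log\tau$, but (4.12) on the characteristic $\xi=\frac13$ shows that this multiple vanishes. We obtain

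$$
(3\xi-1)f''+4\lambda f'=\ell(\ell+1)\frac{1+\xi}{(1-\xi)^2}f .
$$

Finite energy selects the exponent $\ell+1$ at $\xi=1$. At $\xi=\frac13$ the exponents are $0$ and $1-\frac43\lambda$. Since $f\in H^3$ there and $\operatorname{Re}\lambda\ge0$, the function $f$ is analytic at this point.

Thus $f$ is entire. Infinity is a regular singular point, so $f$ is a polynomial, of some degree $i\ge\ell+1$. Its leading coefficient gives

$$
4\lambda=\ell(\ell+1)/i-3(i-1)\le-2\ell .
$$

Hence $\ell=\lambda=0$ and $i=1$. Then $\varphi$ is constant and the limit mode is zero, a contradiction. ∎

### 4.4 Proof of Proposition 4.1

Suppose $v_\lambda$ is a mode with $\operatorname{Re}\lambda\ge0$. Define

$$
\mathcal A_j=(\ell+1)\varphi_j(Y)+Y\varphi_j'(Y),\qquad\text{so that}\qquad\mathcal A_1=(\delta+\tfrac\ell2)\mathcal A_0+\tfrac12Y^2d_0(Y).
$$

From now on $h=h(Y)$.

**Step 1 – high frequencies.** Let $n\ge R^{C_0}$, with $C_0$ large. Put $\mathcal Z=\varphi'(Y)/\varphi(Y)$ and $\Lambda=\lambda+Y\mathcal Z/2$. Use the first formula of (4.2) if $n\ge\varepsilon^{-1/5}$, and the second otherwise. With (4.4) this gives

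$$
\mathcal Z=\sqrt{V+\lambda}\,(1+O(\delta_1)),\qquad\delta_1=\tilde O(n^{-1}+\varepsilon^{1/10}).
$$

The polylogarithmic factor in $\delta_1$ does not depend on $C_0$, so we may assume $\delta_1\to0$. Note that $|\Lambda|$ and $n_1$ agree up to such a factor.

By (4.3) and $\Delta_\ell\varphi=Dg$, at $y=Y$ we have

$$
\varphi_j=\Lambda^j\varphi\,(1+O(\delta_1))\quad(j\le3),\qquad\varphi_j'=\mathcal Z\varphi_j(1+O(\delta_1))\quad(j\le2).
$$

Also $\pi_j=q_j+d_j=\tilde O(n_1^j\min\{a,n_1\})h$, so $|\pi_j|^2/c^2=\tilde O(n_1^{2j+1})h^2$. Therefore

$$
\mathcal F(Y)=2Y^2|\varphi_2|^2\big(\operatorname{Re}(\Lambda\bar{\mathcal Z})+O(\delta_1|\mathcal Z|^3)\big).
$$

If $V\le|\lambda|$, then $\operatorname{Re}(\Lambda\bar{\mathcal Z})\gtrsim|\mathcal Z|^3$.

If $V\ge|\lambda|$, then $\operatorname{Re}(\Lambda\bar{\mathcal Z})\ge-O(\delta_1|\mathcal Z|^3)$. Integrate the second identity of (4.11), with $j=2$, from $Y$ to a point of $[3Y/2,2Y]$, and average over that point. This gives

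$$
\mathcal E\gtrsim\frac\ell Y|\mathcal A_2|^2\gtrsim Y^2|\mathcal Z|^3|\varphi_2|^2 .
$$

Both cases contradict Lemma 4.3(a), since $\Sigma=\tilde O(\alpha)h^2$.

**Step 2 – matching relations.** Let $n\le R^{C_0}$, excluding for now the case $\ell=0$, $|\delta|<\alpha$. Lemma 4.2 gives $\mathcal B=\tilde O(h^2)$. Put $\mathsf a=\delta+\frac\ell2-1$ and $\mathsf b=\ell+\frac12$. We have the contiguous relation

$$
(\ell+1)\Phi+y\Phi'-\tfrac12y^2\Phi=(2\ell+1)y^\ell M(\mathsf a,\mathsf b,\zeta).
$$

Together with (4.2) and (4.3), it yields

$$
\mathcal A_0=(2\ell+1)R^\ell M(\mathsf a,\mathsf b,X)+\tilde O(\varepsilon^{4/5})h,\qquad d_j(Y)=\tilde O(\varepsilon)h . \tag{4.13}
$$

On the other side, integrate the second identity of (4.11) from $Y$ to a point of $[L/2,L]$ and average. For $\ell\le1$, (4.9) and Lemma 4.3(b) give

$$
|\mathcal A_1|^2\lesssim\mathcal B/L . \tag{4.14}
$$

This holds for all solutions (4.6).

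For $\ell\ge2$ we use in addition $|\pi_j|\le|d_j|+y|u_{j+1}|$ and (4.8). They give

$$
\mathcal A_0=\tilde O(L^{-2}+L^{-1}\alpha^{1/2})h=\tilde O(\varepsilon^{3/4})h . \tag{4.15}
$$

**Step 3 – the harmonics $\ell\ge2$.** Let $\nu_i>0$ be the Dirichlet eigenvalues of $-\zeta\partial_\zeta^2-(\mathsf b-\zeta)\partial_\zeta$ on $(0,X)$. Expansion in eigenfunctions gives

$$
\mathcal T(\mathsf a):=\frac{M(\mathsf a+1,\mathsf b+1,X)}{M(\mathsf a,\mathsf b,X)}=\sum_i\frac{c_i}{\mathsf a+\nu_i},\qquad c_i\ge0. \tag{4.16}
$$

For $\mathsf b\ge\frac52$ and $i\ge1$ we have $(\mathsf b)_i\ge\frac53(\frac32)_i$. Comparing power series with $M(-\alpha,\frac32,X)=0$, we find

$$
M(-\tfrac32\alpha,\mathsf b,\zeta)\ge1-\tfrac32\cdot\tfrac35>0\qquad\text{on }[0,X].
$$

Hence all $\nu_i\ge\frac32\alpha$.

Since $\operatorname{Re}\mathsf a\ge-\alpha$, it follows that $|\mathcal T(\mathsf a)|\le3\mathcal T(0)\le3e^X=\tilde O(1/\alpha)$. By (4.13), $|\mathcal A_0|\gtrsim R^{-C}\alpha h$. This contradicts (4.15), because $\alpha\asymp\varepsilon^{1/2}$.

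**Step 4 – localisation for $\ell\le1$.** If $|\lambda|\ge\Lambda_1$, then (4.16) gives $|\mathcal T(\mathsf a)|\lesssim\mathcal T(1)\lesssim1$. If $|\lambda|\le\Lambda_1$, we use the expansion

$$
M(\mathsf a,\mathsf b,X)=\frac{\Gamma(\mathsf b)}{\Gamma(\mathsf a)}e^XX^{\mathsf a-\mathsf b}(1+o(1))+O(X^C). \tag{4.17}
$$

In either case $|\mathcal A_1|\gtrsim R^{-C}\alpha^{1/3}h$, unless $\lambda$ lies within $\alpha^{1/3}$ of a symmetry eigenvalue $\lambda_*$. These eigenvalues are $0$ and $1$ for $\ell=0$, and $\frac12$ for $\ell=1$. Since (4.14) gives $\mathcal A_1=\tilde O(\alpha^{1/2})h$, we must have $|\lambda-\lambda_*|\le\alpha^{1/3}$. The case excluded in Step 2 also lies in this range.

Suppose now that $\lambda\ne\lambda_*$, or that there is a Jordan block at $\lambda=\lambda_*$. Then the divided difference

$$
v^\flat=\frac{\tau^{-\lambda}v_\lambda-\tau^{-\lambda_*}v_{\lambda_*}}{\lambda-\lambda_*}
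$$

is polynomially bounded and of the form (4.6). For $\lambda=\lambda_*$ it is read as a derivative. It remains to show that this is impossible.

**Step 5 – the eigenvalues $\frac12$ and $1$.** Apply Cauchy's formula on $|\lambda'-\lambda_*|=\frac1{10}$, where $h=\tilde O(1/\alpha)$. For $v^\flat$ it gives $s=\tilde O(1/\alpha)$ and $\mathcal B=\tilde O(\alpha^{-2})$. By (4.13) and the simple zero of $1/\Gamma$ at $\mathsf a=0$, we have $|\mathcal A_1|\gtrsim R^{-C}/\alpha$. This contradicts (4.14).

**Step 6 – the eigenvalue $0$.** Here $\ell=0$ and $v_0=v_*=(G,U,2\Theta)$. For a function $F$ of $\lambda$, write $F^\sharp=\alpha(F(\lambda)-F(0))/\lambda$. We apply Cauchy's formula on the circle of radius $r_0=2|\lambda|+3\alpha$.

On this circle Lemma 4.2 applies with $h=\tilde O(r_0/\alpha)$, and the two normalisations differ by a factor $1+O(\varepsilon)$. So an error $\tilde O(\varepsilon^\nu)h$ in $F$ contributes $\tilde O(\varepsilon^\nu)$ to $F^\sharp$.

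The power series give

$$
\Phi^\sharp\sim1-G_0,\qquad(\Phi')^\sharp\sim-G_0',\qquad M(\delta-1,\tfrac12,X)^\sharp\to-2,\qquad M(-\alpha-1,\tfrac12,X)\sim-2X .
$$

Hence (4.2) and (4.13) imply

$$
\varphi'(Y)^\sharp=o(R),\qquad\mathcal A_1^\sharp=-2\alpha X(1+o(1))-2\lambda(1+o(1)).
$$

Next we compute the entropy. Integrate the equation for $\chi$, using $\mathcal K\bar d=\mathcal K\bar p-\mathcal K\bar q$. Across $I$, the pressure $\bar p$ rises from $\tilde O(\varepsilon^{1/10})$ to $q_0(R)+\tilde O(\varepsilon_1)$. Therefore

$$
\chi(Y)=4\int_0^R\Big(\frac yR\Big)^{2(\delta+1-\alpha)}\Phi\,\mathcal Kq_0\,\frac{dy}y-q_0(R)\Phi(R)+\tilde O(\varepsilon^{1/10})h .
$$

By (3.4), the two main terms contribute $X+o(X)$ and $-X+o(X)$ to $\chi(Y)^\sharp$, and they cancel. Since $\sigma(Y)=\varepsilon\chi(Y)/\Theta(Y)+\tilde O(\varepsilon)h$ and $\Theta(Y)\sim\varepsilon X/2$, we get $\sigma(Y)^\sharp=o(1)$.

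The mode $v_*$ has $\varphi'(Y)\sim-R/2$, $\mathcal A_1\sim2\alpha X$ and $\sigma=2+\varepsilon$. We can thus choose $\beta_1=o(1)$ such that $\alpha v^\flat-\beta_1v_*$ has $u_0(Y)=0$. This solution has the form (4.6) with $s=\alpha+\beta_1\lambda$. It satisfies

$$
\sigma(Y)=o(1),\qquad d_j(Y)=\tilde O(\varepsilon),\qquad|\mathcal A_1|\asymp\alpha X+|\lambda| ,
$$

where the last relation uses $\operatorname{Re}\lambda\ge0$.

For radial fields, (4.7) reads

$$
\varphi_{j+1}'=(\delta+j-\tfrac12)\varphi_j'+\tfrac y2d_j+s\varphi'_{*,j},\qquad q_{j+1}=(\delta+j+1)q_j-\tfrac y2\varphi'_{j+1}+sq_{*,j}.
$$

Also $q_0(Y)=Y\varphi_1'(Y)-\mathcal A_1$. So all $u_j,q_j,\pi_j$ with $j\le2$ are $\tilde O(\alpha+|\lambda|)$ at $Y$. Consequently

$$
\mathcal B/L=\tilde O\big((\alpha+|\lambda|)^2/L\big)+o(\alpha^2X^2)=o(|\mathcal A_1|^2).
$$

This contradicts (4.14), and Proposition 4.1 is proved. ∎

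## 5 Nonlinear stability

We now fix $\varepsilon$ so small that Propositions 3.1 and 4.1 hold and $\alpha<\frac1{12}$. In the variables $W=(Z,u,\vartheta)$, where $Z=1/g$, system (2.1) is polynomial:

$$
Z_t=-Z^2d,\qquad u_t=\nabla d-\nabla(Z\vartheta),\qquad\vartheta_t=\varepsilon(d^2-Z\vartheta d). \tag{5.1}
$$

Let $\bar W(t)$ be the self-similar solution. Define

$$
(\mathcal S_{A,x_0,r}W)(x)=(AZ,\ A^{-1}r^{1/2}u,\ A^{-2}r\vartheta)(x_0+r^{1/2}x),
$$

so that $\mathcal S_{r^\alpha,0,r}\bar W(-r)=\bar W(-1)$. We use the norms

$$
[f]_j^2=\sup_{x_0}\int_{\mathbb R^3}e^{-\langle x-x_0\rangle}|\nabla^jf|^2dx,\qquad\|f\|_j=\|f\|_\infty+[f]_j .
$$

For $j\ge2$, the norm $\|f\|_j$ is equivalent to $\sup_{x_0}\|f\|_{H^j(B(x_0,1))}$. If $A\approx r^\alpha$ and $r$ is small, $\mathcal S_{A,x_0,r}$ multiplies $\|\cdot\|_\infty$ by at most $A$ and $[\cdot]_j$ by at most $r^{j/2-1}$.

### 5.1 The leading system

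Let $v(t)$ solve the linearisation of (5.1) about $\bar W$, with data $v$ at $t=-1$. Put $\mathcal T_rv=\mathcal S_{r^\alpha,0,r}v(-r)$.

**Lemma 5.1 (Linear decay).** *For some $N_0\ge8$, the space with norm $\|\cdot\|_{N_0}$ is the direct sum of the span of the symmetry modes and a closed invariant subspace. On this subspace $\|\mathcal T_r\|\le Cr^{c_1}$ for some $c_1>0$.*

**Proof.** Apart from the term $\nabla d$, every coefficient of the linearised system tends to zero at infinity together with its derivatives. Apply $\nabla^j$ and take the weighted $L^2$ estimate on $[-1,-\frac14]$. The dissipation controls $\nabla^jd$. The terms in which no derivative falls on a coefficient have bounds independent of $j$.

The remaining terms are small outside a large ball $B$. Inside $B$ we interpolate between the top-order norms and $L^\infty$. For any $\delta>0$ this gives

$$
[v(t)]_j\le C_0[v]_j+\delta\|v\|_j+C_{j,\delta}|v|_B,\qquad|v|_B=\sup_{[-1,-1/4]\times B}|v(t,x)| ,
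$$

with $C_0$ independent of $j$ and $B$ depending on $j,\delta$.

Now integrate the equations in time and use $\|\nabla^2u\|_\infty\le\delta\|u\|_\infty+C_\delta[u]_j$. This gives

$$
\|v(t)\|_\infty\le(1+\delta)\|v\|_\infty+C_{j,\delta}\big([v]_j+|v|_B\big).
$$

Take $j=N_0$ large, and use the norm $\|v\|_\infty+K_1[v]_j$ with $K_1$ large. Then $\|\mathcal T_{1/4}v\|\le\theta\|v\|+C|v|_B$ with $\theta<1$. The seminorm $|\cdot|_B$ is compact by the Arzelà–Ascoli theorem. Hence the essential spectral radius of $\mathcal T_{1/4}$ is at most $\theta$; see [15].

The spectral subspace for the spectrum of modulus at least one is therefore finite-dimensional. It is invariant under rotations and under all $\mathcal T_r$. So it is spanned by generalised modes with $\operatorname{Re}\lambda\ge0$, and Proposition 4.1 identifies it. ∎

**Lemma 5.2 (One step).** *For any $K_0$ there is a small $r>0$ such that the following holds for all small $\delta$. Let $W$ solve (5.1), with $\|W\|_{N_0+2}$ bounded and $\|W(-1)-\bar W(-1)\|_{N_0}\le\delta$. Then $\|W-\bar W\|_{N_0}\le C_r\delta$ for $t\le-r/2$, as long as $W$ exists.*

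*If $W$ exists up to $-r/2$, there are*

$$
A=r^\alpha(1+O(\delta)),\qquad x_0=O(\delta),\qquad t_0=-r+O(\delta) \tag{5.2}
$$

*such that*

$$
\|\mathcal S_{A,x_0,r}W(t_0)-\bar W(-1)\|_{N_0}\le\delta/K_0 .
$$

*The same conclusions hold with $\bar W$ replaced by $0$, for all parameters of the form (5.2).*

**Proof.** The energy estimate above controls $\|v\|_{N_0}$ and the uniformly local $L^2_tH^{N_0}$ norm of $\operatorname{div}u$. The nonlinear terms of (5.1) are quadratic or cubic in these norms. Hence $W-\bar W$ equals the linear evolution of its data up to an error $O_r(\delta^2)$.

We remove the component along the symmetry modes by changing the amplitude, centre and blow-up time of $\bar W$ by $O(\delta)$. By Lemma 5.1, what remains has size at most $Cr^{c_1}\delta+O_r(\delta^2)$ after rescaling.

Around $0$, the linear flow is bounded on $[-1,0]$, and rescaling gains a factor $r^\alpha$. ∎

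### 5.2 Proof of Theorem 2.2

Given an amplitude $A$ and a time scale $\tau$, rescale space by $\sqrt\tau$ and time by $\tau$. Write the physical fields $1/g,u,\vartheta$ as $Z/A$, $A\tau^{-1/2}u$, $A^2\tau^{-1}\vartheta$. Then (1.1) becomes

$$
\begin{aligned}
Z_t+Au\cdot\nabla Z&=-(1+g)Z^2d,\\
u_t+Au\cdot\nabla u&=(1+g)\big(\nabla d-\mu\operatorname{curl}\operatorname{curl}u-\nabla(Z\vartheta)\big),\\
\vartheta_t+Au\cdot\nabla\vartheta&=\varepsilon(1+g)\big(\kappa\Delta\vartheta+d^2+2\mu(|\mathbb Du|^2-d^2)-Z\vartheta d\big),\\
g_t+Au\cdot\nabla g&=A(1+g)d .
\end{aligned}\tag{5.3}
$$

Here $g=A/Z$, and the period is $P=\tau^{-1/2}$. Let $\mathcal C$ be the period cube centred at the origin. We call a state at $t=-1$ *admissible* if

$$
\sup_{x_0\in\mathcal C}\|W-\bar W(-1)\|_{H^{N_0}(B(x_0,1))}\le\delta,\qquad[W]_N\le B_N, \tag{5.4}
$$

$$
\|g\|_N+A+P^{-1}+\mu+\kappa\le\delta_0 . \tag{5.5}
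$$

Choose $K_0$ large in terms of the norm equivalence constants. Then choose $r$, with $2r^\alpha<\frac12$, and a small $\delta$ from Lemma 5.2. The constants $N$, $B_N$, $\delta_0$ are chosen afterwards, in this order.

**Step 1 – high derivatives.** Let $B_0=1+\sup_{[-1,-r/2]}\|\bar W\|_{C^2}$. As long as $\|W\|_{C^2}\le B_0$ and $t\le-r/2$, we claim that

$$
[W(t)]_N\le C_1[W(-1)]_N+C_N, \tag{5.6}
$$

$$
[g(t)]_N\le C_1[g(-1)]_N+C_{B_N}A,\qquad\|g(t)\|_\infty\le\|g(-1)\|_\infty+CA ,
$$

with $C_1$ independent of $N$.

The weighted estimate for $\nabla^N$ of (5.3) has dissipation

$$
|\nabla^Nd|^2+\mu|\nabla^N\operatorname{curl}u|^2+\varepsilon\kappa|\nabla^{N+1}\vartheta|^2 .
$$

After one integration by parts in the pressure term, the contributions are as follows.

- Terms with all derivatives on one factor are bounded by a fraction of the dissipation plus $C(B_0)|\nabla^NW|^2$.
- Intermediate terms are bounded on unit balls by $C_N(\|W\|_{H^{N-1}}+\|d\|_{H^{N-1}})$. By interpolation, this is at most an arbitrarily small multiple of the top-order norms plus a constant.
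- The shear heating has the factor $\mu$ and is absorbed by the dissipation.
- All other commutators contain $A$ or a derivative of $g$, and are small by (5.5).

Gronwall's lemma proves the claim. We fix $N\ge N_0+3$ with $C_1r^{N/2-1}\le\frac14$, and $B_N\ge2C_N+[\bar W(-1)]_N+1$. Then rescaling restores the bound $[W]_N\le B_N$.

**Step 2 – low derivatives.** We claim that, for small $\delta_0$, an admissible state generates a solution up to $t=-r/2$. We also claim that $\mathcal S_{A',x_0,r}W(t_0)$ again satisfies (5.4), for some parameters $A',x_0,t_0$ of the form (5.2).

Suppose this fails along a sequence $\delta_0\to0$. Stop each solution when $\|W\|_{C^2}$ first reaches $B_0$, if this happens before $-r/2$. Take any sequence of centres in $\mathcal C$. By (5.6), a subsequence of the translated solutions converges in $C_tH^{N-1}_{\rm loc}$ to a solution of (5.1).

If the centres stay bounded, we do not translate, and the limit starts within $C\delta$ of $\bar W(-1)$. If they tend to infinity, the limit starts within $C\delta$ of $0$, by Proposition 3.1(iv). Lemma 5.2 applies in both cases.

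Taking the centres where the $C^2$ norm is attained shows that $B_0$ is never reached. Thus $Z$ and $g$ stay bounded and positive, and $\vartheta$ stays bounded away from zero by the minimum principle. By Theorem 2.1, the solutions exist up to $-r/2$.

Take $A',x_0,t_0$ from the untranslated limit, and take the centres where (5.4) fails after rescaling. This contradicts Lemma 5.2 and proves the claim. The same argument shows that $W$ stays uniformly within $O(\delta)$ of $\bar W$ on $\mathcal C$ during the step.

**Step 3 – iteration.** Successive steps have

$$
\tau_n=r^n\tau_0,\qquad A_{n+1}=A_nr^\alpha(1+O(\delta)).
$$

The $A_n$ are summable. So by (5.6), condition (5.5) persists if its left side is initially much smaller than $\delta_0$. This determines $\delta_*$.

Step $n$ lasts a physical time between $\tau_n/2$ and $\tau_n$. Hence the steps accumulate at a time $T_*\le2\tau_0$, and $T_*-t\asymp\tau_n$ during step $n$. During this step,

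$$
\|u\|_\infty\asymp\|\vartheta\|_\infty^{1/2}\asymp A_n\tau_n^{-1/2},\qquad\min g\lesssim A_n .
$$

For small $\delta$ we have $\tau_n^{2\alpha}\lesssim A_n\lesssim\tau_n^{\alpha/2}$. Thus $T_{\max}=T_*$, and the stated rates hold.

**Step 4 – the open set.** Let $\chi_0$ be a cut-off function supported in the interior of the unit cube and equal to one near the origin. For large $P=\tau_0^{-1/2}$, the periodic state

$$
W_0=\chi_0(x/P)\,\bar W(-1)+\big(1-\chi_0(x/P)\big)(P^{-1},0,P^{-2})
$$

has $Z,\vartheta>0$ and satisfies (5.4) with strict inequalities. We may assume that $2\tau_0$ is less than the prescribed time. Choose $A_0$ so small that $A_0$ and $\|A_0/Z\|_N$ are much smaller than $\delta_0$.

All these conditions are open in $X_N$. The data that satisfy them form the set $\mathcal U$. ∎

## 6 Solutions with random data

Let the coefficients, $T$ and $\mathcal U$ be as in Theorem 2.2, and let $D_0$ be a random variable with values in $X_N$. Consider approximate solutions $(\varrho,\vartheta,u)_{h_n}$ on $(0,T)\times\mathbb T^3$, generated from $D_0$. Let $\Lambda_n$ be the sum of the supremum norms of

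$$
\varrho_{h_n}^{-1},\qquad(1-b\varrho_{h_n})^{-1},\qquad\vartheta_{h_n},\qquad\vartheta_{h_n}^{-1},\qquad u_{h_n}.
$$

We call the method *conditionally convergent* if, almost surely, every subsequence with bounded $\Lambda_n$ converges in $L^1$ to the strong solution on $(0,\min\{T,T_{\max}\})$. This is the kind of property that [11] derives from consistency and weak–strong uniqueness.

**Theorem 6.1 (Singularities are not negligible).** *Suppose that the law of $D_0$ has full support in $X_N$ or, more generally, that $\mathcal P\{D_0\in\mathcal U\}>0$. Then*

$$
\mathcal P\{T_{\max}<T\}>0,
$$

*and no conditionally convergent method is bounded in probability on $(0,T)$.*

**Proof.** A law of full support charges the open set $\mathcal U$, so the first assertion follows from Theorem 2.2.

If $(\Lambda_n)$ were bounded in probability, Fatou's lemma would give $\liminf\Lambda_n<\infty$ almost surely. Passing to the limit along a bounded subsequence, the strong solution would almost surely be bounded on $(0,\min\{T,T_{\max}\})$. This fails on the event $\{D_0\in\mathcal U\}$. ∎

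**Remark 6.2.** The theorem applies whenever $\big(\log\frac{b\varrho_0}{1-b\varrho_0},\log\vartheta_0,u_0\big)$ is a non-degenerate Gaussian field in $H^N$. For such data, a statistical theory of (1.1), (1.2) based on strong solutions must allow for blow-up, even on arbitrarily short time intervals.

## References

1. H. W. Alt, S. Luckhaus, Quasilinear elliptic-parabolic differential equations, *Math. Z.* 183 (1983).
2. A. Biasi, Self-similar solutions to the compressible Euler equations and their instabilities, *Commun. Nonlinear Sci. Numer. Simul.* 103 (2021).
3. J. Bricmont, A. Kupiainen, Universality in blow-up for nonlinear heat equations, *Nonlinearity* 7 (1994).
4. T. Buckmaster, G. Cao-Labora, J. Gómez-Serrano, Smooth imploding solutions for 3D compressible fluids, *Forum Math. Pi* 13 (2025).
5. G. Cao-Labora, J. Gómez-Serrano, J. Shi, G. Staffilani, Non-radial implosion for compressible Euler and Navier–Stokes in $\mathbb T^3$ and $\mathbb R^3$, arXiv:2310.05325.
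6. J. Chen, S. Shkoller, V. Vicol, Smooth and stable Euler implosions, arXiv:2605.00808.
7. M. Dafermos, I. Rodnianski, The red-shift effect and radiation decay on black hole spacetimes, *Comm. Pure Appl. Math.* 62 (2009).
8. A.-L. Dalibard, C. Perrin, Existence and stability of partially congested propagation fronts in a one-dimensional Navier–Stokes model, *Commun. Math. Sci.* 18 (2020).
9. E. DiBenedetto, A. Friedman, Bubble growth in porous media, *Indiana Univ. Math. J.* 35 (1986).
10. E. Feireisl, M. Lukáčová-Medviďová, Convergence of a stochastic collocation finite volume method for the compressible Navier–Stokes system, *Ann. Appl. Probab.* 33 (2023).
11. E. Feireisl, M. Lukáčová-Medviďová, B. She, Y. Yuan, Convergence of numerical methods for the Navier–Stokes–Fourier system driven by uncertain initial/boundary data, arXiv:2401.05674.
12. E. Feireisl, M. Lukáčová-Medviďová, B. She, Y. Yuan, Convergence and error analysis of compressible fluid flows with random data: Monte Carlo method, arXiv:2205.04125.
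13. Y. Gu, X. Huang, Implosion for the three-dimensional full compressible Navier–Stokes equations, arXiv:2612.07259.
14. G. Guderley, Starke kugelige und zylindrische Verdichtungsstöße in der Nähe des Kugelmittelpunktes bzw. der Zylinderachse, *Luftfahrtforschung* 19 (1942).
15. H. Hennion, Sur un théorème spectral et son application aux noyaux lipchitziens, *Proc. Amer. Math. Soc.* 118 (1993).
16. P.-L. Lions, N. Masmoudi, On a free boundary barotropic model, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 16 (1999).
17. M. Lukáčová-Medviďová, B. She, Y. Yuan, Convergence analysis of the Monte Carlo method for random Navier–Stokes–Fourier system, arXiv:2304.00594.
18. F. Merle, P. Raphaël, I. Rodnianski, J. Szeftel, On the implosion of a compressible fluid I, II, *Ann. of Math.* 196 (2022).
19. F. W. J. Olver, *Asymptotics and Special Functions*, Academic Press, 1974.
20. P. H. Roberts, C. C. Wu, Structure and stability of a spherical implosion, *Phys. Lett. A* 213 (1996).
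21. F. Shao, S. Wang, D. Wei, Z. Zhang, Blow-up of the 3-D compressible Navier–Stokes equations for monatomic gases, arXiv:2501.15701.
22. A. I. Vol'pert, S. I. Hudjaev, On the Cauchy problem for composite systems of nonlinear differential equations, *Math. USSR-Sb.* 16 (1972).
23. T. Ważewski, Sur un principe topologique de l'examen de l'allure asymptotique des intégrales des équations différentielles ordinaires, *Ann. Soc. Polon. Math.* 20 (1947).
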